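\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Alt}{\mathfrak{A}_{16}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Mod}{\mathrm{Mod}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{thm:exotic}}
\newtheorem*{corB}{Corollary~\ref{cor:symplectic}}
\newtheorem*{thmC}{Theorem~\ref{thm:groups}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Exotically knotted Lagrangian spheres from disk fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By capping off Lagrangian disk fillings with the core of a single Weinstein handle, we construct infinitely many Lagrangian spheres in a closed, simply connected symplectic $4$-manifold that are topologically isotopic and pairwise smoothly inequivalent. We also construct infinitely many homotopic Lagrangian spheres whose complements have distinct fundamental groups.
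\end{abstract}

\maketitle

\section{Introduction}

When a Weinstein $2$-handle is attached along a Legendrian knot, each Lagrangian disk filling of the knot closes up to a Lagrangian sphere. All of these spheres are then present in any symplectic manifold that contains the handlebody. Capovilla-Searle~\cite{CS}, building on~\cite{CG,CN}, applied this principle to fillings of genus one and found infinite families of exact tori in Milnor fibers. Those tori are smoothly isotopic and differ only symplectically. The Lagrangian knot problem~\cite{Arnold,EP} asks whether homotopic Lagrangian surfaces can already differ as smooth submanifolds. Vidussi~\cite{Vidussi} and Fintushel and Stern~\cite{FStori} showed that tori can. For spheres in a closed, simply connected symplectic $4$-manifold we know of no example in the literature. We show that spheres can be smoothly knotted in infinitely many ways, even within one topological isotopy class:

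\begin{theorem}\label{thm:exotic}
There is a closed, simply connected symplectic $4$-manifold $(X,\omega)$ containing Lagrangian spheres $S_1,S_2,\ldots$ such that
\begin{enumerate}
\item any two of the spheres are related by an ambient topological isotopy, and
\item for $k\neq l$, no diffeomorphism of $X$ takes $S_k$ to $S_l$.
\end{enumerate}
\end{theorem}

Perturbing the symplectic form gives the following corollary:

\begin{corollary}\label{cor:symplectic}
For every $N$, there is a symplectic form on $X$ with $N$ symplectic spheres of square $-2$ that are topologically isotopic and pairwise smoothly inequivalent.
\end{corollary}

Placed in a different closed manifold, the same family of spheres is knotted topologically:

\begin{theorem}\label{thm:groups}
There is a closed, simply connected symplectic $4$-manifold containing infinitely many homotopic Lagrangian spheres whose complements have finite fundamental groups of distinct orders.
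\end{theorem}

Most earlier results on Lagrangian spheres point toward smooth uniqueness. See Hind~\cite{Hind} for $T^*S^2$, and Li and Wu~\cite{LW} and Borman, Li and Wu~\cite{BLW} for rational surfaces. Seidel's symplectically knotted spheres~\cite{Seidel99} are smoothly isotopic to one another. They are also images of a single sphere under symplectomorphisms, and no family of that kind can satisfy Theorem~\ref{thm:exotic}(2). In manifolds with boundary, finite families of smoothly distinct surfaces are available. Hayden~\cite{Hayden} constructed exotically knotted disks and symplectic spheres, and Capovilla-Searle and Pan~\cite{CSP} give Legendrians with arbitrarily many smoothly non-isotopic exact fillings. The tori of~\cite{Vidussi,FStori} are distinguished by surgeries along them, and these surgeries have no counterpart for spheres.

We distinguish our spheres by the Seiberg--Witten invariants of finite covers of their complements. The use of gauge theory on covers to detect exotic surfaces goes back to Finashin, Kreck and Viro~\cite{FKV}. The first difficulty is to find a Lagrangian sphere whose complement has nontrivial covers at all. Its group must be normally generated by an involution, and the boundary $\mathbb{RP}^3$ must be null-homologous in the classifying space of the group. We realize the group $\Z^{15}\rtimes\Alt$, where $\Alt$ is the alternating group, by combining the lantern relation with the monodromy of a pencil on a Kummer quartic.

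The second difficulty is to make infinitely many spheres Lagrangian for one symplectic form. In analogy with the tori of~\cite{CS}, all of our spheres lie in one small Weinstein domain $W$, where they consist of a fixed core and a varying disk filling. The fillings come from moving a critical value of a Lefschetz fibration around a loop. We may then perform any symplectic surgery away from $W$. A Fintushel--Stern knot surgery~\cite{FSknots} does not change the topological type of the spheres, but it records in the covers how many times the loop was traversed.

\subsection{Outline of the article}
Section~\ref{sec:background} collects what we need about Lefschetz fibrations, knot surgery and Seiberg--Witten invariants. In Section~\ref{sec:holonomy} we prove the technical lemmas on mapping class groups. In Section~\ref{sec:construction} we build the spheres, show that they are topologically isotopic, and prove Theorem~\ref{thm:groups}. Section~\ref{sec:distinguish} completes the proofs of Theorem~\ref{thm:exotic} and Corollary~\ref{cor:symplectic}.

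\section{Background}\label{sec:background}

\subsection{Lefschetz fibrations and Lagrangian spheres}

See~\cite{GS,Seidelbook} for Lefschetz fibrations and~\cite{FM} for mapping class groups. For a compact oriented surface $F$, the group $\Mod(F)$ is taken relative to the boundary, and $\tau_v$ is the right-handed Dehn twist along $v$. If $F$ has genus $3$ and connected boundary, then $\Mod(F)$ is perfect~\cite[Section 5.1]{FM}. Our fibrations are trivialized near the boundaries of their fibers.

An embedded path joining two critical values, and avoiding the others, is a \textbf{matching path} if its two vanishing cycles are isotopic in the middle fiber. The two thimbles then glue to a \textbf{matching sphere} of square $-2$. In a surface with boundary, the embedded circles in an essential isotopy class form a contractible space. Hence, when the vanishing cycle is essential, the path determines the sphere up to smooth isotopy.

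\begin{lemma}\label{lem:matching}
Let $W$ be a $4$-dimensional Liouville domain given by an exact Lefschetz fibration over a compact surface with boundary. Then every matching sphere is smoothly isotopic in $W$ to a Lagrangian sphere.
\end{lemma}

\begin{proof}
The two Lagrangian thimbles meet the middle fiber in isotopic exact curves, and such curves are Hamiltonian isotopic. As in~\cite[Section 16g]{Seidelbook}, deform the connection along the path by this isotopy, and add a large multiple of a Liouville form of the base. The thimbles now form a Lagrangian sphere. The deformation is a Liouville homotopy, so by~\cite[Proposition 11.8]{CE} this sphere is isotopic to a Lagrangian sphere in the completion of the original $W$. The negative Liouville flow carries the sphere and the isotopy into $W$.
\end{proof}

Suppose that an endpoint $p$ of the matching path is joined to the boundary of the base by an arc that otherwise avoids the path and the critical values. Deleting a neighborhood of this arc leaves a fibration $W_0$, and $W$ is obtained from $W_0$ by attaching a Weinstein handle along the Legendrian lift of the vanishing cycle of $p$. The thimble of $p$ is the core of the handle, and the other thimble is a disk filling of the attaching circle.

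\begin{lemma}\label{lem:node}
Consider a Lefschetz fibration over a disk with fiber $F$ and two critical values, joined by a matching path with vanishing cycle $\delta$. The complement of the matching sphere has fundamental group $\pi_1(F)/\langle\!\langle\delta^2\rangle\!\rangle$.
\end{lemma}

\begin{proof}
Outside an annulus around $\delta$ the fibration is a product. The subfibration with annular fiber is modeled on the function $z$ on $\{xy=z^2-1\}\cong T^*S^2$. Collapsing the sphere gives $\{xy=z^2\}=\C^2/\pm1$, where $(x,y,z)=(u^2,v^2,uv)$. The core of a regular fiber lifts to a path from $(u,v)$ to $(-u,-v)$, so it generates $\pi_1((\C^2\setminus 0)/\pm1)=\Z/2$. The lemma follows from van Kampen's theorem.
\end{proof}

\subsection{Knot surgery}

Let $T$ be a torus of square zero in a closed oriented $4$-manifold $M$, and let $K\subset S^3$ be a knot. The \textbf{knot surgery} $M_K$ replaces a tubular neighborhood $\nu T$ by $S^1\times(S^3\setminus\nu K)$, gluing the longitude of $K$ to the meridian of $T$. If $T$ is symplectic and $K$ is fibered, this is a symplectic sum~\cite{FSknots,Gompf95}, and it leaves the symplectic form unchanged away from $T$.

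By a \textbf{nucleus} of $T$ we mean a submanifold $N\subset M$ obtained from $\nu T$ by attaching three $2$-handles, with any framings, along a meridian and along push-offs of two curves that form a basis of $H_1(T)$.

\begin{lemma}\label{lem:nucleus}
For each nucleus $N$ of $T$ there is an orientation-preserving homeomorphism $f_N:M\to M_K$ equal to the identity outside $N$. If $M$ is simply connected, these can be chosen so that the induced map on $H_2$ is independent of $N$.
\end{lemma}

\begin{proof}
The complement $N\setminus\nu T$ is simply connected, and hence so are $N$ and $N_K$. A basis of $H_2(N)$ is given by $T$ and a dual sphere. Replacing a meridian disk of this sphere by a Seifert surface gives a basis of $H_2(N_K)$ with the same unimodular intersection form. So $\partial N$ is a homology sphere, and by~\cite{Freedman,Boyer} this isometry is realized by a homeomorphism that is the identity on $\partial N$.

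Now let $M$ be simply connected. The group $H_2(M\setminus\nu T)$ maps onto $T^\perp\subset H_2(M)$. The kernel is generated by the two rim tori, which also bound in $M_K$. This gives a canonical map $T^\perp\to H_2(M_K)$, and $f_N$ induces it on $T^\perp=\Z T\oplus H_2(M\setminus N)$. Finally, an isometry of $H_2(M)$ that fixes $T^\perp$ pointwise sends a class $x$ with $x\cdot T=1$ to $x+jT$. Comparing squares gives $j=0$.
\end{proof}

\subsection{Seiberg--Witten invariants}

For a closed oriented $4$-manifold $M$ with $b^+>1$, let
$$\SW_M=\sum_{\mathfrak s}\SW(\mathfrak s)\,t^{PD(c_1(\mathfrak s))}\in\Z[H_2(M)/\mathrm{torsion}].$$
Up to sign, this Laurent polynomial is preserved by orientation-preserving diffeomorphisms. We write $E(j)$ for the simply connected elliptic surface with a section of square $-j$. We use four results.

\begin{enumerate}[label=(SW\arabic*)]
\item If $M$ is symplectic, then $\SW_M\neq0$ and $M$ has simple type~\cite{Taubes95,Taubes96}.
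\item If $M$ has simple type and $Z\subset M$ is an embedded sphere of square $-r<0$, then $|\kappa\cdot Z|\leq r$ for every exponent $\kappa$ of $\SW_M$. This is the adjunction inequality of~\cite{OS}, applied to $Z$ with a trivial handle added.
\item If $M$ is the fiber sum of $M'$ and $E(j)$ along a regular fiber $T$ of a cusp neighborhood in $M'$, and $b^+(M')>1$, then $(t^T-t^{-T})^j$ divides $\SW_M$.
\item If $T\subset M$ has a nucleus $N$, then $\SW_{M_K}=\pm\SW_M\cdot\Delta_K(t^{2T})$. Here $\Delta_K$ is the symmetrized Alexander polynomial, and homology is identified by $f_N$.
\end{enumerate}

For (SW3) and (SW4) see~\cite{FSknots}. In the generality stated, with no assumption on $\pi_1(M)$, they are cases of Taubes' product formula along essential $3$-tori~\cite{Taubes01}, together with~\cite{MT} for the knot exterior.

\section{Dehn twists and holonomy}\label{sec:holonomy}

Let $\Lambda\subset\Z^{16}$ be the lattice of vectors with coordinate sum zero, and set
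$$\Pi=\Lambda\rtimes\Alt,\qquad \mu=(1\,2)(3\,4)\cdots(15\,16)\in\Alt.$$
The group $\Pi$ is finitely presented and has the following three properties.

\begin{enumerate}[label=($\Pi$\arabic*)]
\item It contains a subgroup $(\Z/2)^4$ whose fifteen involutions are all conjugate to $\mu$. This subgroup is given by the regular representation.
\item It is normally generated by $\mu$. Indeed, $\Alt$ is simple, and the vectors $s(\lambda)-\lambda$ with $s\in\Alt$ and $\lambda\in\Lambda$ span $\Lambda$.
\item Each subgroup $m\Lambda$ is characteristic, because $\Lambda$ is the largest abelian normal subgroup. We write $G_m=\Pi/m\Lambda$.
\end{enumerate}

\begin{definition}
A \textbf{marked surface} is a compact connected oriented surface $F$ with one boundary component, together with a homomorphism $\rho:\pi_1(F)\to\Pi$ that kills the boundary loop. The basepoint lies on $\partial F$. The \textbf{holonomy} of a loop is its image under $\rho$, taken up to conjugacy for a free loop. We set
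$$\Gamma=\{f\in\Mod(F)\mid\rho\circ f_*=\rho\}.$$
An \textbf{enlargement} of $F$ is a boundary connected sum with another marked surface.
\end{definition}

Elements of $\Gamma$ extend by the identity to any enlargement, so relations among them persist. We have $\tau_v\in\Gamma$ if $\rho(v)=1$, and $\tau_v^2\in\Gamma$ if $\rho(v)^2=1$. Suppose that $Q\subset F$ is a subsurface with connected boundary. By van Kampen's theorem, any element of $\Mod(Q)$ that preserves $\rho|_{\pi_1(Q)}$ lies in $\Gamma$. In particular,
\begin{equation}\label{eq:perfect}
\Mod(Q)\subset[\Gamma,\Gamma]\quad\text{if $Q$ has genus $3$ and $\rho$ is trivial on $\pi_1(Q)$.}
\end{equation}

A \textbf{handle} is a marked one-holed torus whose meridian has trivial holonomy. The holonomy of its longitude is arbitrary. To \textbf{correct} an embedded curve or arc, we enlarge $F$ by a handle and take the band sum with the longitude. In this way the curve or arc can be given any holonomy. The next lemma is in the spirit of the stabilization arguments of~\cite{Livingston,DT}.

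\begin{lemma}\label{lem:conjugate}
Let $v$ and $v'$ be oriented nonseparating simple closed curves with conjugate holonomy. After an enlargement, some element of $\Gamma$ takes $v$ to $v'$.
\end{lemma}

\begin{proof}
Add a handle $H$ whose longitude has holonomy $h$ conjugate to $\rho(v)$. It suffices to take $v$ to this longitude. Choose a curve $v^*$ outside $H$ that meets $v$ once, and correct it to have trivial holonomy. Let $H'$ be a regular neighborhood of $v\cup v^*$. Join $H'$ to $H$ by an arc, corrected so that $v$ also has holonomy $h$ when based along it.

A neighborhood $Q$ of $H$, $H'$ and the arc has genus $2$ and connected boundary. On $\pi_1(Q)$ the map $\rho$ has cyclic image, so it factors through $H_1(Q)$. It is therefore preserved by an element of $\Mod(Q)$ that exchanges $(v,v^*)$ with the longitude and meridian of $H$.
\end{proof}

\begin{lemma}\label{lem:commutator}
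Let $v$ be a nonseparating simple closed curve in a marked surface.
\begin{enumerate}
\item If $\rho(v)=1$, then $\tau_v\in[\Gamma,\Gamma]$ after an enlargement.
\item If $\rho(v)$ is conjugate to $\mu$, then $\tau_v^2\in[\Gamma,\Gamma]$ after an enlargement.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), add a summand of genus $3$ with trivial holonomy, and apply Lemma~\ref{lem:conjugate} and~\eqref{eq:perfect}.

For (2) we use two relations. Let $Q_1$ be a four-holed sphere in which every boundary loop has holonomy $\mu$. The square of the lantern relation is
\begin{equation}\label{eq:lantern}
\tau_{\partial_1}^2\tau_{\partial_2}^2\tau_{\partial_3}^2\tau_{\partial_4}^2=(\tau_x\tau_y\tau_z)^2,
\end{equation}
where $x$, $y$ and $z$ have trivial holonomy.

Next, let $V=(\C^2/\Z^4)/\pm1\subset\mathbb{CP}^3$ be a Kummer quartic. Its smooth locus has fundamental group $\Z^4\rtimes\{\pm1\}$. Map this group to $(\Z/2)^4\subset\Pi$ by reducing the translation part modulo $2$. The local group at the node $n/2$, for $n\in\Z^4$, is generated by $z\mapsto n-z$. So the sixteen local generators map to the sixteen elements of $(\Z/2)^4$.

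Take a generic pencil of plane sections of $V$, and let $Q_2$ be a smooth member with disks around the four base points removed. A member through a node has the local model of Lemma~\ref{lem:node}. Its monodromy is a squared twist $\tau_{d_i}^2$, where $d_i$ represents the local generator. Every other singular member contributes one twist along a curve that is null-homotopic in the smooth locus. The monodromy of the pencil gives the relation
\begin{equation}\label{eq:kummer}
\big(\text{a product of }\tau_{d_1}^2,\ldots,\tau_{d_{16}}^2\text{ and these other twists}\big)=\text{the boundary multitwist of }Q_2.
\end{equation}
By ($\Pi$1), fifteen of the $d_i$ have holonomy conjugate to $\mu$. All other curves in~\eqref{eq:kummer} have trivial holonomy. Every component of a plane section contains a base point, so all the curves are nonzero in $H_1(Q_2)$.

Extend the holonomy of each $Q_i$ to its double by the folding map. The curves in~\eqref{eq:lantern} and~\eqref{eq:kummer} are nonseparating in the doubles. Remove a disk from each mirror half, and enlarge $F$ by the two resulting marked surfaces. Then enlarge further, applying Lemma~\ref{lem:conjugate} and part (1) to the finitely many curves involved. Let $\xi$ be the class of $\tau_v^2$ in the abelianization of $\Gamma$. The two relations become $4\xi=0$ and $15\xi=0$, so $\xi=0$.
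\end{proof}

The next lemma uses a device from~\cite{ABKP}.

\begin{lemma}\label{lem:kernel}
Suppose that $\rho$ is onto. After an enlargement, $\ker\rho$ is normally generated by nonseparating simple closed curves $v_1,\ldots,v_n$ with $\tau_{v_j}\in[\Gamma,\Gamma]$.
\end{lemma}

\begin{proof}
Since $\Pi$ is finitely presented, $\ker\rho$ is normally generated by finitely many immersed loops. Isotope each loop so that it meets a collar of $\partial F$ and has all its double points there. At each double point add a handle with trivial holonomy, and send one strand over it. Send each loop over one more such handle. Each loop is now a simple curve, and together with the meridian of its last handle it spans a one-holed torus with trivial holonomy.

Add three further handles with trivial holonomy. Let the $v_j$ be the modified loops together with the meridians and longitudes of all the new handles. They normally generate the new kernel, and each lies in a subsurface to which~\eqref{eq:perfect} applies.
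\end{proof}

We now fix the fiber of our fibrations. Let $F_0$ be a four-holed sphere, with standard generators $x_1,x_2,x_3$ of its fundamental group. Let $\delta=x_1x_2$ and $e=x_2x_3$ be the usual simple curves meeting twice, and let $g=\tau_\delta(e)$. Since $F_0$ is planar, $[g]=[e]$ in $H_1(F_0)$. With $\lambda=(1,0,-1,0,\ldots,0)\in\Lambda$, send $x_1,x_2,x_3$ to $\mu\lambda^{-1},\lambda,\lambda^{-1}$ respectively. Then
\begin{equation}\label{eq:holonomy}
\rho(\delta)=\mu,\qquad\rho(e)=1,\qquad\rho(g)=\mu\lambda\mu^{-1}\lambda^{-1}=(-1,1,1,-1,0,\ldots,0)\in\Lambda.
\end{equation}

\begin{proposition}\label{prop:fiber}
There is a marked surface $(F,\rho)$ containing $F_0$, with $\rho$ onto, and with the following additional data.
\begin{enumerate}
\item A subsurface $P$ of genus $3$ with connected boundary and trivial holonomy, disjoint from $F_0$, such that $F\setminus(F_0\cup P)$ is connected and contains $\partial F$.
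\item An embedded arc $\zeta$ outside $P$, with ends on $\partial P$, that crosses $g$ exactly once and has trivial holonomy when closed up in $P$.
\item Nonseparating simple closed curves $v_1,\ldots,v_n$ that normally generate $\ker\rho$.
\end{enumerate}
Moreover, $\tau_\delta^2$, $\tau_e$ and all the $\tau_{v_j}$ lie in $[\Gamma,\Gamma]$.
\end{proposition}

\begin{proof}
Start with the double of $F_0$ with a disk removed from its mirror half. The curves $\delta$, $e$ and $g$ are nonseparating in it. Add handles to make $\rho$ onto, and add the summand $P$. Since $g$ is nonseparating, some arc with ends on $\partial P$ crosses it once. Correct this arc away from $g$ to get $\zeta$. Then apply Lemma~\ref{lem:commutator} to $\delta$ and $e$, and finally apply Lemma~\ref{lem:kernel}.
\end{proof}

By (2), the arc $\tau_g^{-k}(\zeta)$ has holonomy $w^k$, where $w$ is a fixed conjugate of $\rho(g)^{\pm1}$. By~\eqref{eq:holonomy}, $w$ is a primitive vector of $\Lambda$, so it has order $m$ in $G_m$.

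\section{Constructing infinitely many Lagrangian spheres in a closed manifold}\label{sec:construction}

Fix curves $a,a',b,b'$ in $P$ such that $a$ meets $a'$ once, $b$ meets $b'$ once, and $a\cup a'$ is disjoint from $b\cup b'$. We build a Lefschetz fibration $\E\to\Sigma$ with fiber $F$ over a closed surface
$$\Sigma=B\cup A_0\cup A_1\cup C.$$
The pieces are glued in this order. Here $A_0$ and $A_1$ are annuli, and $B$ and $C$ have positive genus and connected boundary.

\begin{itemize}
\item Over $B$ the vanishing cycles are $a,b,a',b'$. The fibration is a product outside $P$, and its boundary monodromy is trivial. This is possible because $\Mod(P)$ is perfect.
\item Over $A_0$ the fibration is $F\times A_0$. Let $\gamma$ and $\gamma'$ be disjoint core circles of $A_0$, with $\gamma$ nearer to $B$.
\item Over $A_1$ the fibration is a product outside $F_0$. There are three critical values $p_2,p_1,q$. Their vanishing cycles are $\delta,\delta,e$, along consecutive vanishing paths that start on the inner boundary $A_0\cap A_1$.
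\item Over $C$ the vanishing cycles are $a',b',v_1,\ldots,v_n$, and the monodromies along the handles of $C$ lie in $\Gamma$. By Proposition~\ref{prop:fiber} and~\eqref{eq:perfect}, these monodromies can be chosen so that the fibration closes up.
\end{itemize}

Let $W$ be the subfibration over $A_1$ with fiber $F_0$. Let $\sigma$ be the matching path from $p_1$ to $p_2$ that runs between their vanishing paths, and let $S\subset W$ be its matching sphere. The given vanishing path $\ell_e$ to $q$ is disjoint from $\sigma$. A Hurwitz move past $p_1$ gives a second vanishing path $\ell_g$ to $q$, which crosses $\sigma$ once. We order the three paths, clockwise or counterclockwise, so that the vanishing cycle of $\ell_g$ is $\tau_\delta(e)=g$.

Capping off the fibers of $\E$ with disks gives a closed fibration with a section $\Sigma$ of square zero. Choose a Lefschetz fibration $Y\to S^2$ with fiber $\Sigma$ whose vanishing cycles include $\gamma$ and normally generate $\pi_1(\Sigma)$. It exists because every product of positive twists can be completed to a positive relation~\cite{AO}. The complement $Y^\circ$ of a neighborhood of a fiber is simply connected. Define
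$$M_0=\E\cup_{\Sigma\times S^1}Y^\circ.$$

\begin{lemma}\label{lem:ambient}
The manifold $M_0$ is simply connected, and $\pi_1(M_0\setminus S)\cong\Pi$. The inclusion of $F\times A_0$ induces $\rho$ on $\pi_1(F)$ and kills $\gamma$. Moreover, $M_0$ has a symplectic form that is a product on $F\times A_0$, and for which $W$ is a Liouville domain as in Lemma~\ref{lem:matching}.
\end{lemma}

\begin{proof}
Let $\Sigma^*$ be the complement of a disk around $\sigma$ and of small disks around the other critical values. The monodromy over $\Sigma^*$ lies in $\Gamma$. A boundary point of the fiber gives a section, so $\pi_1(\E|_{\Sigma^*})=\pi_1(F)\rtimes\pi_1(\Sigma^*)$. Gluing in $Y^\circ$ kills $\pi_1(\Sigma^*)$ and $\partial F$, and therefore identifies $x$ with $f_*(x)$ for each monodromy $f$. Restoring the small disks kills their vanishing cycles. By Lemma~\ref{lem:node}, restoring the disk around $\sigma$, with $S$ removed, kills $\delta^2$. All of these relators lie in $\ker\rho$, and they include the $v_j$. Hence $\pi_1(M_0\setminus S)\cong\Pi$. Putting $S$ back kills $\mu$, so $\pi_1(M_0)=1$ by ($\Pi$2).

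Choose a Liouville form on $F$ for which $F_0$ and $P$ are Liouville subdomains. This is possible by Proposition~\ref{prop:fiber}(1). All vanishing cycles are homologically essential, so we can represent them by exact curves. Represent the remaining monodromies by products of twists along exact curves. This makes $\E$ an exact fibration over each of the four pieces of $\Sigma$, with the stated product regions. Isotopic exact symplectomorphisms of a surface are Hamiltonian isotopic, so the pieces can be glued after changing the connection in collars of $\partial B$ and $\partial C$.

Cap off the fibers and add a large multiple of an area form on $\Sigma$. The result is a symplectic form with a symplectic section. On $W$, the added term is the differential of a large multiple of a Liouville form of $A_1$, so $W$ is a Liouville domain. Finally, $Y$ is symplectic with symplectic fibers~\cite[Theorem 10.2.18]{GS}. After rescaling $Y$, we obtain $M_0$ as a symplectic sum~\cite{Gompf95}.
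\end{proof}

Let $F_0^+$ be a slightly larger copy of $F_0$, and let $W^+\supset W$ be the subfibration with fiber $F_0^+$ over $B\cup A_0\cup A_1$. The diffeomorphisms in the next lemma move $q$ once around the annulus. They are versions of the fishtail twist of~\cite{Gompf10}.

\begin{lemma}\label{lem:push}
There are diffeomorphisms $\Psi_g$ and $\Psi_e$, supported in the interior of $W^+$, with the following properties.
\begin{enumerate}
\item Over $A_0$ we have $\Psi_g=\tau_g\times\mathrm{id}$.
\item The sphere $S_k=\Psi_g^k(S)$ is a matching sphere in $W$, and it is homologous to $S$ in $W$.
\item $\Psi_e$ fixes $S$ pointwise.
\item In any closed oriented $4$-manifold containing $W^+$, the maps $\Psi_g$ and $\Psi_e$ have the same action on $H_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in\{g,e\}$. Let $A_v\subset A_1$ be a regular neighborhood of the union of $\ell_v$ and the inner boundary. This is an annulus whose only critical value is $q$. Over $R=B\cup A_0\cup A_v$, the fibration $W^+$ is a product outside an annular neighborhood of $v$. Let $U_v\to R$ be the subfibration with this annulus as fiber. Let $\theta$ be the product of opposite Dehn twists along the two boundary circles of $A_v$.

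We lift $\theta$ to a fiber-preserving diffeomorphism. The monodromy around the inner circle is trivial, so the twist there lifts as a product. The monodromy around the outer circle is $\tau_v$. The twist there lifts, by the suspension flow, to a map that is the identity on the outer side and is $\tau_v^{\pm1}$ on each fiber on the inner side. Choose the direction of $\theta$ so that the exponent is $+1$. Rotation-invariant twists of an annulus commute, so we can interpolate fiberwise to the twist along a parallel copy of $v$ near the boundary of the annulus. The fibration is a product there, and so this fiberwise twist extends over the rest of $R$.

Outside $U_v$ the lift is $\mathrm{id}\times\theta$. Choose an isotopy $\theta_s$ from the identity to $\theta$, supported in $A_v$ and allowed to move $q$. Outside $U_v$, replace the lift by
$$(x,z)\mapsto(x,\theta_{\chi(x)}(z)),$$
where $\chi$ equals $1$ on $F_0$ and $0$ near $\partial F_0^+$. This defines $\Psi_v$. Shrinking the support of $\chi$ isotopes $\Psi_v$ to a diffeomorphism supported in a slightly larger copy of $U_v$.

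Property (1) holds by construction, and (3) holds because $A_e$ misses $\sigma$. The map $\Psi_g$ preserves the fibration on $W$, so $S_k$ is a matching sphere over $\theta^k(\sigma)$. The curve $\delta$ is homologous in $F_0$ to a union of boundary-parallel curves, which miss $g$. Hence $S$ is homologous in $W$ to a cycle that misses $U_g$, and (2) follows.

For (4), recall that a diffeomorphism supported in a submanifold $\iota:U\hookrightarrow M$ acts on $H_2(M)$ by $x\mapsto x+\iota_*\mathrm{var}(\iota^!x)$. Here $\iota^!$ is restriction to $H_2(U,\partial U)$, and $\mathrm{var}:H_2(U,\partial U)\to H_2(U)$ depends only on the diffeomorphism of $U$. Up to homotopy, $U_v$ is $v\times B$ with a disk attached along $v$. So $H_1(U_v)$ is free and $H_2(U_v)=[v]\otimes H_1(B)$. By duality, $\iota_*$ determines $\iota^!$. The constructions for $g$ and $e$ are identified by a diffeomorphism $U_g\to U_e$ that covers the identity of $B$ and takes $g$ to $e$. Since $[g]=[e]$ in $H_1(F_0)$, the two maps $\iota_*$ agree.
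\end{proof}

All the paths $\theta^k(\sigma)$ agree near $p_2$ and otherwise miss a fixed arc from $p_2$ to the outer boundary of $A_1$. Thus the spheres $S_k$ share the core of one Weinstein handle, and differ by the choice of a disk filling of its attaching circle. By Lemma~\ref{lem:matching}, each $S_k$ is isotopic within $W$ to a Lagrangian sphere.

The curve $a'$ is a vanishing cycle over both $B$ and $C$. This gives a matching sphere $Z_a\subset M_0$, which over $A_0\cup A_1$ is the product of $a'$ with an arc. Define $Z_b$ from $b'$ in the same way. Both spheres are disjoint from $W$.

\begin{lemma}\label{lem:perturb}
Consider finitely many disjoint product tori in $F\times A_0$, each meeting $Z_a$ transversely in one point. They become symplectic after a small change of the symplectic form supported away from $W$.
\end{lemma}

\begin{proof}
We follow~\cite[Lemma 1.6]{Gompf95}. The tori are Lagrangian. Let $\eta$ be a Thom form of $Z_a$ supported away from $W$. It has nonzero integral on each torus. After adding exact forms supported near the tori, $\eta$ restricts to an area form on each of them. Add a small multiple of $\eta$ to the symplectic form.
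\end{proof}

\begin{thmC}
There is a closed, simply connected symplectic $4$-manifold containing infinitely many homotopic Lagrangian spheres whose complements have finite fundamental groups of distinct orders.
\end{thmC}

\begin{proof}
Close up $\zeta$ inside $P$ to a simple curve $u$ that meets $a'$ once. Use Lemma~\ref{lem:perturb} to form the symplectic sum $X'$ of $M_0$ and $E(1)$ along $u\times\gamma$ and a fiber. The complement of a fiber in $E(1)$ is simply connected, and hence so is $X'$. The domain $W\subset X'$ is unchanged, so each $S_k$ has a Lagrangian representative. These spheres are homologous by Lemma~\ref{lem:push}(2), and therefore homotopic.

The map $\Psi_g^{-k}$ identifies $X'\setminus S_k$ with the sum of $M_0\setminus S$ and $E(1)$ along $\tau_g^{-k}(u)\times\gamma$. Its fundamental group is $\Pi/\langle\!\langle w^k\rangle\!\rangle$. By~\eqref{eq:holonomy} the orbit of $w$ spans $\Lambda$, so this group is $G_k$. It has order $k^{15}\cdot16!/2$.
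\end{proof}

We now define the manifold of Theorem~\ref{thm:exotic}. Let $c'\subset P$ be a band sum of $a$ and $b$ along an arc that avoids $a'$ and $b'$. Extend $\zeta$ inside $P$ to an embedded arc from $a$ to $b$. Choose the extension to leave $a$ and $b$ on the same sides as the arc for $c'$, and to have interior disjoint from $a,a',b,b'$. Let $c$ be the band sum of $a$ and $b$ along this arc. Set
$$c_k=\tau_g^{-k}(c),\qquad T_k=c_k\times\gamma,\qquad T'=c'\times\gamma'.$$
Then $\Psi_g^k(T_k)=T_0$. Each of these tori meets $Z_a$ once and $Z_b$ once.

Let $M$ be the fiber sum of $M_0$ and $E(5)$ along $T'$, using the product framing of $T'$. Let
$$X=M_K$$
be the knot surgery along $T_0$, where $K$ is the $(2,5)$ torus knot. By Lemma~\ref{lem:perturb}, both $M$ and $X$ are symplectic and contain the Liouville domain $W$.

Since $c'$ has trivial holonomy, $M$ is simply connected and $\pi_1(M\setminus S)=\Pi$. The torus $T'$ misses $W^+$, so $\Psi_g$ and $\Psi_e$ are defined on $M$. Replacing a meridian disk of $T'$ by a punctured section of $E(5)$ turns each of $Z_a$ and $Z_b$ into a sphere of square $-7$ in $M\setminus S$. We keep the same names for these spheres.

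\begin{lemma}\label{lem:Tknucleus}
Each $T_k$ has a nucleus $N_k\subset M\setminus S$.
\end{lemma}

\begin{proof}
The curves $c_k$, $a$ and $b$ bound a pair of pants $J_k\subset F$. Choose a point $z\in\gamma$, and vanishing paths from $z$ into $B$ with vanishing cycles $a$ and $b$, all disjoint from the path of $Z_a$. The two thimbles together with $J_k\times\{z\}$ form an embedded disk with boundary $c_k\times\{z\}$.

The surface $F\setminus(J_k\cup a')$ is connected, because $a$, $a'$ and $b$ are independent in homology. Choose an arc in it from a point $x\in c_k$ to $\partial F$. The product of this arc with $\gamma$, together with the thimble of $\gamma$ in $Y^\circ$, is an embedded disk with boundary $\{x\}\times\gamma$.

The interiors of the two disks are disjoint from each other and from $T_k$. Both disks miss $T'$ and $Z_a$. None of these surfaces meets $W$. A regular neighborhood of the union of $T_k$, $Z_a$ and the two disks is the required nucleus.
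\end{proof}

\begin{proposition}\label{prop:topological}
The manifold $X$ is simply connected, and the spheres $S_k\subset X$ are all related by ambient topological isotopies.
\end{proposition}

\begin{proof}
The submanifold $\Psi_g^k(N_k)$ is a nucleus of $T_0$ disjoint from $S_k$. By Lemma~\ref{lem:nucleus} there are homeomorphisms $f_k:M\to X$, all inducing the same map on $H_2$, such that $f_k$ is the identity on $S_k$. In particular $\pi_1(X)=1$. By Lemma~\ref{lem:push}(3) and (4), the homeomorphism
$$f_k\circ\Psi_g^k\circ\Psi_e^{-k}\circ f_0^{-1}$$
of $X$ takes $S_0=S$ to $S_k$ and acts trivially on homology. Every such homeomorphism of a closed, simply connected $4$-manifold is isotopic to the identity, by the theorem of Perron and Quinn~\cite{Perron,Quinn}. See also~\cite{GGHKP}.
\end{proof}

\section{Distinguishing the spheres with finite covers}\label{sec:distinguish}

We will not compute the Seiberg--Witten polynomials of our covers. It is enough to count the directions in which they have large factors.

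Let $H$ be a free abelian group of finite rank, and let $f\in\Z[H]$ be nonzero. The \textbf{breadth} of a Laurent polynomial in one variable is the difference between its highest and lowest exponents. For a primitive $x\in H$, let $d_x(f)$ be the largest breadth of a Laurent polynomial in $t^x$ that divides $f$.

The ring $\Z[H]$ has unique factorization, and Newton polytopes add under multiplication. It follows that $d_x(ff')=d_x(f)+d_x(f')$. It also follows that for every linear function $\phi$ on $H$,
\begin{equation}\label{eq:width}
\sum_{\pm x}d_x(f)\,|\phi(x)|\leq\max_\kappa\phi(\kappa)-\min_\kappa\phi(\kappa),
\end{equation}
where $\kappa$ runs over the exponents of $f$, and each pair $\pm x$ is counted once. For a closed oriented $4$-manifold $V$ with $b^+>1$ and $\SW_V\neq0$, define
$$n(V)=\#\{\pm x\mid d_x(\SW_V)>6\}.$$
This number is finite and is invariant under orientation-preserving diffeomorphisms.

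\begin{thmA}
There is a closed, simply connected symplectic $4$-manifold $(X,\omega)$ containing Lagrangian spheres $S_1,S_2,\ldots$ such that
\begin{enumerate}
\item any two of the spheres are related by an ambient topological isotopy, and
\item for $k\neq l$, no diffeomorphism of $X$ takes $S_k$ to $S_l$.
\end{enumerate}
\end{thmA}

\begin{proof}
By Lemma~\ref{lem:matching}, the spheres $S_k\subset W\subset X$ are smoothly isotopic to spheres that are Lagrangian for one symplectic form. Proposition~\ref{prop:topological} gives (1). We prove (2) in four steps.

\smallskip
\textbf{The covers.} We have $\pi_1(X\setminus S_k)\cong\Pi$. Take the cover of the exterior of $S_k$ that corresponds to $m\Lambda$. Since $\mu\notin m\Lambda$, its boundary components are $3$-spheres. Cap them off with balls to obtain a closed manifold $X_{k,m}$.

A diffeomorphism of $X$ that takes $S_k$ to $S_l$ preserves orientation, because both spheres have square $-2$. By ($\Pi$3) it lifts to the covers, and by Cerf's theorem the lift extends over the balls. It therefore gives $X_{k,m}\cong X_{l,m}$ for every $m$.

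Let $M_m$ be the closed manifold obtained in the same way from $(M,S)$. A punctured neighborhood of a Lagrangian sphere is symplectomorphic to a punctured neighborhood of the origin in $\C^2/\pm1$, so $M_m$ is symplectic. The nucleus $N_k$ has $|G_m|$ disjoint lifts, so $b^+(M_m)>1$.

The map $\Psi_g^{-k}$ identifies $(X,S_k)$ with the result of knot surgery on $(M,S)$ along $T_k$. Hence $X_{k,m}$ is obtained from $M_m$ by knot surgery along all the lifts $T_{k,h}$, $h\in G_m$, of $T_k$. Write $f=\SW_{M_m}$, which is nonzero by (SW1). By (SW4),
\begin{equation}\label{eq:product}
\SW_{X_{k,m}}=\pm f\cdot\prod_{h\in G_m}\Delta_K\big(t^{2T_{k,h}}\big).
\end{equation}
Since $K$ is fibered of genus $2$, each factor in the product has breadth $8$ in the variable $t^{T_{k,h}}$.

\smallskip
\textbf{The homology classes of the lifts.} Let $\gamma''$ be a core circle of $A_0$ between $\gamma$ and $\gamma'$. Then $T''=c'\times\gamma''$ is isotopic in $M$ to a fiber of $E(5)$. Over the annulus between $\gamma$ and $\gamma''$, the cover is the product of this annulus with the $G_m$-cover $\widetilde F$ of $F$.

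Index the lifts of $P$ by $h\in G_m$. Accordingly, write $a_h$, $b_h$, $Z_{a,h}$, $Z_{b,h}$ and $T''_h$ for the lifts of $a$, $b$, $Z_a$, $Z_b$ and $T''$. Orient $a$ and $b$ so that $[c']=[a]+[b]$. The band of $c_k$ has holonomy $w^k$, so the lift of the pair of pants $J_k$ that contains $a_h$ also contains $b_{hw^k}$. Therefore
\begin{equation}\label{eq:classes}
[T''_h]=[(a_h+b_h)\times\gamma],\qquad[T_{k,h}]=[(a_h+b_{hw^k})\times\gamma].
\end{equation}
Among the lifts of $Z_a$ and $Z_b$, the torus $T''_h$ meets only $Z_{a,h}$ and $Z_{b,h}$, and the torus $T_{k,h}$ meets only $Z_{a,h}$ and $Z_{b,hw^k}$. Each of these intersections is a single point. So all the classes in~\eqref{eq:classes} are primitive, and the directions $\pm[T_{k,h}]$ are distinct for distinct $h$.

Recall that $w$ has order $m$ in $G_m$. If $m$ divides $k$, then $[T_{k,h}]=[T''_h]$. Otherwise $[T_{k,h}]\neq\pm[T''_h]$.

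\smallskip
\textbf{The factors of $f$.} View the copy of $E(5)$ attached at $T''_h$ as the fiber sum of $E(1)$ and $E(4)$. By (SW3),
\begin{equation}\label{eq:lower}
d_{T''_h}(f)\geq8.
\end{equation}
The sphere $Z_{a,h}$ has square $-7$. By (SW1) and (SW2), the right side of~\eqref{eq:width} is at most $14$ when $\phi$ is intersection with $Z_{a,h}$. Both $T''_h$ and $T_{k,h}$ meet this sphere once. Hence
\begin{equation}\label{eq:upper}
d_{T_{k,h}}(f)\leq14-8=6\quad\text{if $m$ does not divide $k$.}
\end{equation}

\smallskip
\textbf{The count.} If $m$ divides $k$, then by~\eqref{eq:lower} the new factors in~\eqref{eq:product} lie in directions that are already counted by $n(M_m)$. If $m$ does not divide $k$, then by~\eqref{eq:upper} they lie in $|G_m|$ distinct directions that are not counted by $n(M_m)$, and each has breadth $8$. We conclude that
$$n(X_{k,m})=\begin{cases}n(M_m)&\text{if $m$ divides $k$,}\\ n(M_m)+|G_m|&\text{otherwise.}\end{cases}$$
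For $1\leq k<l$, take $m=l$. Then $n(X_{k,l})\neq n(X_{l,l})$, so no diffeomorphism of $X$ takes $S_k$ to $S_l$.
\end{proof}

\begin{corB}
For every $N$, there is a symplectic form on $X$ with $N$ symplectic spheres of square $-2$ that are topologically isotopic and pairwise smoothly inequivalent.
\end{corB}

\begin{proof}
Take the Lagrangian spheres of Theorem~\ref{thm:exotic}, and a closed $2$-form $\eta$ that is positive on their common homology class. For each $k\leq N$, choose a form $\eta_k$ cohomologous to $\eta$ that restricts to an area form on $S_k$. For small $\varepsilon>0$, the $N$ segments from $\omega+\varepsilon\eta_k$ to $\omega+\varepsilon\eta$ consist of cohomologous symplectic forms. By Moser's theorem, each $S_k$ with $k\leq N$ is smoothly isotopic to a sphere that is symplectic for $\omega+\varepsilon\eta$.
\end{proof}

\end{document}
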